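\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\df}{\stackrel{\rm def}{=}}
\newcommand{\Mono}{{\rm Mono}}
\newcommand{\exm}{{\rm ex}_{\min}}
\newcommand{\nm}[1]{\|#1\|}

\title{Counterexamples to Tur\'an's $(3,5)$- and $(3,6)$-conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tur\'an conjectured that a 3-graph in which every $t$ vertices span an edge must have edge density at least $4/(t-1)^2-o(1)$. For $t=5$ this says that $\pi(K_5^3)=3/4$, that is, that the complete bipartite 3-graph is asymptotically the densest $K_5^3$-free 3-graph.

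\bigskip
We disprove the conjecture for $t=5$ and for $t=6$ by showing that
\begin{itemize}
\item $\pi(K_5^3)\geq 3/4+2\cdot 10^{-29}$;
\item $\pi(K_6^3)\geq 21/25+2\cdot 10^{-11}$.
\end{itemize}
It follows that the conjecture fails for every $t\geq 5$, which leaves the tetrahedron as its only open case. For $t=5$ there are counterexamples that become complete bipartite after deleting an arbitrarily small fraction of the vertices. All constructions are explicit and are verified by hand.
\end{abstract}

\section{Introduction}

Tur\'an's theorem \cite{Tur} tells us how few edges a graph can have if it has no independent set of a given size. The same question for hypergraphs, raised in the same paper, has not been answered even asymptotically in any non-trivial case. For 3-uniform hypergraphs ({\em 3-graphs}) there has at least been a conjectured answer.

Let $I^3_t$ be the 3-graph with $t$ vertices and no edges. Let $\exm(n;I^3_t)$ be the least number of edges in an $n$-vertex 3-graph with no independent set of size $t$, and put
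$$
\pi_{\min}(I^3_t)\df\lim_{n\to\infty}\frac{\exm(n;I^3_t)}{\binom n3}.
$$
By complementation, the Tur\'an density of the complete 3-graph is $\pi(K^3_t)=1-\pi_{\min}(I^3_t)$. Tur\'an \cite{Tur61} conjectured that $\pi_{\min}(I^3_t)=4/(t-1)^2$; see the surveys \cite{Sid,Kee}. We call the case of a given $t$ the {\em $(3,t)$-conjecture}. The conjectured values for $t=4,5,6$ are $4/9$, $1/4$ and $4/25$. Flag algebra computations give the lower bounds $0.442211$ \cite{JPILY}, $0.2304$ and $0.1416$ (see \cite{BCL}), respectively.

\medskip
The cases $t=4$ and $t=5$ have had parallel histories. For $t=4$, the examples of Tur\'an, Brown \cite{Bro} and Kostochka \cite{Kos} all come from oriented graphs without induced oriented 4-cycles, via a construction of Fon-der-Flaass \cite{Fon}. Razborov \cite{fdf} proved the bound $4/9$ for two large classes of 3-graphs obtained in this way. He suggested approaching the full conjecture by recovering such a structure, perhaps loosely, from an arbitrary 3-graph, and he carried this out under additional assumptions in \cite{forb}.

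For $t=5$, Tur\'an's example is the disjoint union of two equal cliques. More generally, the triangles and anti-triangles of any graph without induced pentagons form a 3-graph without independent 5-sets. By Goodman's formula \cite{Goo}, its density is at least $1/4-o(1)$, with asymptotic equality when all degrees are close to $n/2$. For odd $n$, Tur\'an's example can be improved by $O(n)$ edges (see \cite{Sid,Kee}). Bluskov, de Heer and Sidorenko \cite{BHS}, whose work is the closest to ours, found pentagon-free graphs attaining Goodman's exact bound for all odd $n\geq 17$, $n\neq 27$. These improvements do not affect the density. In the positive direction, Falgas-Ravry and Vaughan \cite{FaV} proved the $(3,5)$-conjecture for 3-graphs in which no five vertices span exactly two edges.

\medskip
Our main result (Theorem \ref{main}) is that the $(3,5)$-conjecture is false:
$$
\pi_{\min}(I^3_5)<1/4.
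$$
We also disprove the $(3,6)$-conjecture (Theorem \ref{six}), and disjoint unions then give counterexamples for all $t\geq 5$ (Corollary \ref{all}). In particular, the analogue of Razborov's program cannot succeed for $t=5$: the conjectured bound holds for all 3-graphs coming from graphs, but not in general. We do not settle the case $t=4$.

Both counterexamples are obtained in two steps. We first change a graph consisting of two equal cliques on an $\epsilon$-fraction of its vertices. The graph stays pentagon-free, and it stays so close to regular that Goodman's formula charges only $O(\epsilon^4)$ for the change. The new structure allows us to give another small set of vertices cheaper links, which do not come from the graph. This saves $\Omega(\epsilon^3)$.

\medskip
Section \ref{prel} collects notation and standard facts and states the results. Section \ref{warm} treats $t=6$, which turns out to be the easier case. The main result is proved in Section \ref{mainsec}, and Section \ref{concl} contains open questions.

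\section{Preliminaries} \label{prel}

To avoid rounding and lower-order terms, we describe blow-ups in the continuous setting. A vertex set $\Omega$ is a finite union of bounded intervals, and $|X|$ is the Lebesgue measure of $X\subseteq\Omega$. The cardinality of a finite set $I$ is denoted by $\#I$. Edges of graphs and 3-graphs on $\Omega$ consist of distinct points. For each of our graphs and 3-graphs there is a partition of $\Omega$ into finitely many intervals such that being an edge depends only on the intervals containing the points.

For a graph $G$, $\nm G$ is the measure of the set of {\em ordered} pairs forming an edge, and the {\em degree} $d(x)$ is the measure of the neighborhood of $x$. For a 3-graph $H$, $\nm H$ is the measure of the set of ordered triples forming an edge, and $\alpha(H)$ is the largest cardinality of a set containing no edge. The {\em link} of a point $v$ is the graph of all pairs that form an edge of $H$ with $v$. A triple has {\em type} $XYZ$ if it can be written as $\{x,y,z\}$ with $x\in X$, $y\in Y$, $z\in Z$. We write $K(X)$ for the complete graph on $X$ and $K(X,Y)$ for the complete bipartite graph between disjoint sets $X,Y$. Thus
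$$
\nm{K(X)}=|X|^2,\qquad \nm{K(X,Y)}=2|X||Y|.
$$

If we choose $n$ points, distributed among the intervals in proportion to their lengths, then $H$ induces on them a 3-graph of edge density $\nm H/|\Omega|^3+o(1)$. Therefore,
\begin{equation} \label{sample}
\alpha(H)<t\ \Longrightarrow\ \pi_{\min}(I^3_t)\leq \nm H/|\Omega|^3.
\end{equation}

\subsection{Monochromatic triples}

For a graph $G$, let $\Mono(G)$ be the 3-graph whose edges are the triples spanning either three edges or no edges of $G$.

\begin{fact}[\cite{Goo}] \label{goodman}
$\displaystyle\nm{\Mono(G)}=\frac{|\Omega|^3}4+3\int_\Omega\Bigl(d(x)-\frac{|\Omega|}2\Bigr)^2dx.$
\end{fact}
\begin{proof}
A triple outside $\Mono(G)$ has exactly two points adjacent to precisely one other point of the triple, and a triple in $\Mono(G)$ has none. Hence $|\Omega|^3-\nm{\Mono(G)}=3\int d(x)(|\Omega|-d(x))\,dx$.
\end{proof}

Call a 4-set {\em alternating} if it is independent in $\Mono(G)$. A graph and its complement have the same alternating sets. Call $G$ {\em pentagon-free} if it has no {\em induced} cycle of length 5.

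\begin{fact} \label{alt}
Let $Q$ be an alternating set in $G$.
\begin{enumerate}
\item[a)] Every point of $Q$ has both a neighbor and a non-neighbor among the other three points.
\item[b)] The points of $Q$ can be named $a,b,c,d$ so that $ab,cd$ are edges and $ac,bd$ are non-edges.
\end{enumerate}
\end{fact}
\begin{proof}
If a point is adjacent to the other three, then either two of them complete a triangle with it, or these three span no edges. The complementary case is symmetric, so a) holds. Thus $Q$ induces a perfect matching, a path or a 4-cycle, which gives b).
\end{proof}

In an independent 5-set of $\Mono(G)$ every point has exactly two neighbors, by Fact \ref{alt} a). This gives the following well-known observation (see \cite[Proposition 1]{BHS}).

\begin{fact} \label{five}
If $G$ is pentagon-free then $\alpha(\Mono(G))\leq 4$.
\end{fact}

A set $U$ is a {\em module} of $G$ if every point outside $U$ is adjacent to all of $U$ or to none of it. To {\em contract} $U$ is to delete all its points but one.

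\begin{fact} \label{pent}
\begin{enumerate}
\item[a)] The complement of a pentagon-free graph is pentagon-free.
\item[b)] A point whose neighborhood is a clique lies in no induced pentagon.
\item[c)] A graph whose vertex set is covered by two cliques is pentagon-free.
\item[d)] If a module induces a pentagon-free graph, and contracting it gives a pentagon-free graph, then the whole graph is pentagon-free.
\end{enumerate}
\end{fact}
\begin{proof}
The pentagon is self-complementary, has no triangles, and has no modules of cardinality 2, 3 or 4.
\end{proof}

We use part d) to assemble almost regular pentagon-free graphs from smaller regular ones. This way of building examples appears already in \cite{BHS}.

\subsection{Rewiring}

Let $H_0$ be a 3-graph on $\Omega$ and let $V\subseteq\Omega$ have measure $\nu$. For a graph $L$ on $\Omega\setminus V$ and a set $N\subseteq\Omega\setminus V$, we let $H_0[V;L,N]$ be the 3-graph whose edges are:
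\begin{itemize}
\item the edges of $H_0$ disjoint from $V$;
\item the triples $\{v,x,y\}$ with $v\in V$ and $xy\in L$;
\item all triples of the types $VVN$ and $VVV$.
\end{itemize}
If $H_0$ itself has this form, say $H_0=H_0[V;L_0,N_0]$, then
\begin{equation} \label{rewire}
\nm{H_0[V;L,N]}-\nm{H_0}=3\nu\bigl(\nm L-\nm{L_0}\bigr)+3\nu^2\bigl(|N|-|N_0|\bigr).
\end{equation}

\subsection{Main results and related conjectures}

\begin{conjecture}[Tur\'an's $(3,t)$-conjecture]
$\pi_{\min}(I^3_t)=4/(t-1)^2$.
\end{conjecture}

For $t=3$ this value is attained by the complete 3-graph. For $t=4$ it is attained by Tur\'an's example, which has three equal parts $T_1,T_2,T_3$ and all triples of the types $T_iT_iT_i$ and $T_iT_iT_{i+1}$ $(i\in\mathbb Z_3)$. For larger $t$ one takes disjoint unions of these two.

We prove the following.

\begin{theorem} \label{six}
$\pi_{\min}(I^3_6)\leq 4/25-2\cdot 10^{-11}$.
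\end{theorem}

\begin{theorem} \label{main}
\begin{enumerate}
\item[a)] $\pi_{\min}(I^3_5)\leq 1/4-2\cdot 10^{-29}$.
\item[b)] For every $\epsilon>0$ there is $\delta>0$ with the following property. For all large $n$, some $n$-vertex 3-graph without independent 5-sets has edge density at most $1/4-\delta$ and becomes the disjoint union of two equal cliques after deleting at most $\epsilon n$ vertices.
\end{enumerate}
\end{theorem}

Part a) also refutes, for all large $n$, the exact form of the conjecture for an even number of vertices, $\exm(2n;I^3_5)=2\binom n3$.

\begin{corollary} \label{all}
For every $t\geq 5$, $\displaystyle\pi_{\min}(I^3_t)\leq (1-10^{-29})\frac 4{(t-1)^2}$.
\end{corollary}
\begin{proof}
For each $a\in\{2,3,4,5\}$ we have, after scaling, a 3-graph $H_a$ on a set of measure $a$ with $\alpha(H_a)\leq a$ and $\nm{H_a}\leq 4a$. For $a=4,5$ the constructions proving Theorems \ref{main} and \ref{six} give $\nm{H_a}\leq 4a(1-8\cdot10^{-29})$. Write $t-1$ as a sum of fours and fives and at most one summand equal to 2 or 3. The fours and fives make up at least $4/7$ of this sum. The disjoint union $H$ of the corresponding 3-graphs lives on a set of measure $t-1$ and satisfies $\alpha(H)\leq t-1$ and $\nm H\leq 4(t-1)(1-10^{-29})$. Now apply \eqref{sample}.
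\end{proof}

\section{Warm-up: proof of Theorem \ref{six}} \label{warm}

We start with a pentagon-free graph that is close to two cliques. We then add a third part to one of these cliques, turning it into Tur\'an's example for $t=4$. Finally, we rewire a small set $V$.

\medskip\noindent
{\bf The graph.} Let $m\df 80$, $\nu\df 1/10$ and $u\df 3m+3+\nu$. Take disjoint sets of the following measures:
$$
\begin{array}{c|cccc|c|ccc|c}
\text{set}&V&A&Z&J&D&Y&C&B&R\\ \hline
\text{measure}&\nu&3m&2&1&u&1&2&2u-3&u
\end{array}
$$
Let $\Omega$ be their union, $\Omega_0\df\Omega\setminus R$ and $T\df V\cup A\cup Z\cup J$. Then $|T|=u$, $|\Omega_0|=4u$ and $|\Omega|=5u$. Split $Z$ into two parts $Z_1,Z_2$ of measure 1, split $A$ into $A_1,\ldots,A_m$ of measure 3, and split $J$ into $J_1,\ldots,J_m$ of measure $1/m$. The graph $G$ on $\Omega_0$ consists of:
\begin{itemize}
\item $K(T\cup D)$, with $K(Z_1,Z_2)$ and all $K(J_i,A_i)$ removed;
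\item $K(B\cup C)$;
\item $K(Y,B\cup Z\cup J)$ and $K(C,J)$.
\end{itemize}

This graph is pentagon-free. Indeed, $Z,Y,C,B$ are modules inducing pentagon-free graphs, so we may contract them to points $z,y,c,b$. The only neighbors of $b$ are then $y$ and $c$, and every other neighbor of $c$ is adjacent to $y$. So $b$ lies in no induced pentagon. Once $b$ is deleted, the neighborhoods of $y$ and $c$ are the cliques $J\cup\{z\}$ and $J$, so these two points can be deleted as well. What remains is covered by the cliques $J$ and $V\cup A\cup D\cup\{z\}$.

Points of $V\cup D$ have degree $2u$. Points of $Z$ have degree $(2u-1)+1=2u$, and points of $J\cup Y\cup C\cup B$ have degree $(2u-3)+2+1=2u$. Points of $A$ have degree $2u-1/m$. By Fact \ref{goodman},
$$
\nm{\Mono(G)}=16u^3+9/m.
$$

\medskip\noindent
{\bf Adding the part $R$.} All triples of type $DDT$ are triangles of $G$. Let $H_0$ be the 3-graph on $\Omega$ obtained from $\Mono(G)$ by deleting these triples and adding all triples of the types $DDR$, $RRR$ and $RRT$. Then
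\begin{equation} \label{hzero}
\nm{H_0}=16u^3+9/m-3u^3+(3u^3+u^3+3u^3)=\frac 4{25}|\Omega|^3+\frac 9m.
\end{equation}
Every deleted triple has two points in $D$. Together with Fact \ref{five}, this gives the following.
\begin{itemize}
\item[$(*)$] An independent set of $H_0$ that misses $R$ and has at most one point in $D$ is independent in $\Mono(G)$, and hence has at most four points.
\end{itemize}

We claim that $\alpha(H_0)\leq 5$. An independent set $I$ has at most two points in $D$ and at most two in $R$. If $I$ misses $R$, then $(*)$ applies after deleting at most one point. If $I$ meets $R$, then $\#(I\cap D)\leq 1$ and $(*)$ applies to $I\setminus R$. It remains to exclude the case when $\#(I\cap R)=2$ and $Q\df I\setminus R$ is an alternating set of $G$.

In this case $Q$ misses $T$, so $Q\subseteq D\cup B\cup Y\cup C$. We use Fact \ref{alt} a) three times. A point of $Q\cap D$ would have no neighbors in $Q$, so $Q$ misses $D$. A point of $Q\cap B$ would then have no non-neighbors, so $Q$ misses $B$. A point of $Q\cap Y$ would then have no neighbors. Thus $Q$ lies in the clique $C$, a contradiction.

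\medskip\noindent
{\bf Rewiring.} Let $L_\ast$ consist of $K(R)$ and of those edges of $G$ that lie inside $A\cup J\cup D$ but not inside $D$. Then $H_0=H_0[V;L_0,N_0]$, where $N_0\df (T\cup D)\setminus V$ and
$$
L_0\df L_\ast\cup K(Z,A\cup J\cup D)\cup K(Z_1)\cup K(Z_2)\cup K(Y)\cup K(Y,C).
$$
Next, the link in $H_0$ of any point of $Z$, restricted to $\Omega\setminus(V\cup Z)$, is
$$
L_Z\df L_\ast\cup K(J,Y).
$$
This is because, in $\Omega_0\setminus(V\cup Z)$, its neighbors form the set $A\cup J\cup D\cup Y$ and its non-neighbors form the clique $B\cup C$.

Fix an interval $W\subseteq D$ of measure 2, and let
$$
L\df L_Z\cup K(W)\cup K\bigl(Z,(D\cup R)\setminus W\bigr),\qquad H\df H_0[V;L,N_0\cup Y].
$$
We check that every independent set $I$ of $H$ has at most five points. Note that $\#(I\cap V)\leq 2$.
\begin{itemize}
\item If $I$ misses $V$, it is independent in $H_0$.
\item If $I\cap V=\{v\}$ and $I$ misses $Z$, replace $v$ by a point of $Z$. Since $L_Z\subseteq L$, the resulting set is independent in $H_0$.
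\item If $I\cap V=\{v\}$ and $I$ meets $Z$, then $I$ misses $(D\cup R)\setminus W$ and has at most one point in $W$. So $(*)$ applies to $I\setminus\{v\}$.
\item If $\#(I\cap V)=2$, then $I\setminus V\subseteq R\cup B\cup C$. It has at most one point in $R$, since $K(R)\subseteq L$, and at most two in the clique $B\cup C$.
\end{itemize}

Finally, since $|A\cup J\cup D|=2u-2-\nu$,
\begin{align*}
\nm{L_0}-\nm{L_\ast}&=4(2u-2-\nu)+1+1+1+4=8u-1-4\nu,\\
\nm{L}-\nm{L_\ast}&=2+4+4(2u-2)=8u-2.
\end{align*}
By \eqref{rewire}, $\nm H-\nm{H_0}=3\nu(4\nu-1)+3\nu^2=-3/20$. Now \eqref{hzero} gives
$$
\nm H=\frac 4{25}|\Omega|^3+\frac 9{80}-\frac 3{20}=\frac 4{25}|\Omega|^3-\frac 3{80}.
$$
As $|\Omega|^3=1215.5^3<1.8\cdot 10^9$, Theorem \ref{six} follows from \eqref{sample}.

\section{Proof of Main Result} \label{mainsec}

In Section \ref{warm}, a point of $V$ together with four points of $Z$ was allowed to be independent. For $t=5$ it is not, and the new link has to pay for destroying all alternating sets inside $Z$. Everything depends on this price.

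Call a graph $\Lambda$ a {\em blocker} for a graph $F$ on the same set if every alternating set of $F$ contains an edge of $\Lambda$. Suppose that $F$ lives on a set of measure $z$ and that all its degrees equal $\Delta$. We define the {\em saving} of $\Lambda$ as
$$
\sigma\df z\Delta-\Delta^2-\nm\Lambda.
$$

\begin{example}
Let $F$ be a disjoint union of cliques of measure $\Delta$. An alternating set consists of two edges from different cliques. So the edges of all cliques but one form a blocker, and its saving is exactly 0.
\end{example}

The proof splits into two independent parts. In Section \ref{gadget} we find a regular pentagon-free graph having a blocker with positive saving. In Section \ref{plant} we show that any such graph yields a counterexample.

\subsection{Finding a cheap blocker} \label{gadget}

\begin{lemma} \label{blocker}
There is a pentagon-free graph $F$ on a set of measure $88$, with all degrees equal to $12$, that has a blocker with saving $2$.
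\end{lemma}

Informally, we choose a set $M$ of measure $\Delta$ and take as a blocker the edges disjoint from $M$ together with the non-edges inside $M$. This again has saving 0. The graph is designed so that one family of these edges, called $K(P_1,P_2)$ below, is superfluous.

\begin{proof}
We begin with a finite graph $F_0$ on 22 vertices. For $i=1,2$ take disjoint sets $M_{i1},M_{i2}$ of three vertices each, singletons $P_i,X_{i1},X_{i2}$, and a set $S_i$ of two vertices. Let $M_i\df M_{i1}\cup M_{i2}$ and $X_i\df X_{i1}\cup X_{i2}$. The graph $F_0$ is the union of:
\begin{itemize}
\item $K(M_i\cup P_i\cup X_i)$ and $K(M_i\cup P_i\cup S_i)$ for $i=1,2$;
\item $K(X_{ij},M_{3-i,j})$ for $i,j=1,2$;
\item $K(P_1,P_2)$.
\end{itemize}
A vertex of $M_i$ has $8+2+1=11$ neighbors, and so does the vertex of $P_i$. A vertex of $X_i$ has $8+3=11$ neighbors, and a vertex of $S_i$ has 8. The neighborhood of a vertex of $S_1\cup S_2$ is a clique, and the other vertices are covered by the two cliques $M_i\cup P_i\cup X_i$. So $F_0$ is pentagon-free.

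Take four disjoint copies of $F_0$. For every $s\in S_1\cup S_2$, join the four copies of $s$ to each other by {\em vertical} edges. The resulting graph $F_1$ has 88 vertices and is 11-regular.

It is also pentagon-free. An induced pentagon would have to use a vertical edge. Two vertical edges with a common end lie in a triangle, so the vertical edges of the pentagon are disjoint. Since the pentagon returns to the copy where it starts, there are exactly two of them, $ss'$ and $rr'$, with $s,r$ in one copy and $s',r'$ in another. The rest of the pentagon consists of paths of lengths 1 and 2, one joining $s$ to $r$ and the other joining $s'$ to $r'$. But $sr$ is an edge if and only if $s'r'$ is, so the pentagon has a chord.

Let $F$ be obtained from $F_1$ by replacing every vertex with a clique on a unit interval, and every edge with a complete bipartite graph. Then $F$ lives on a set of measure 88, all its degrees equal 12, and it is pentagon-free by Fact \ref{pent} d). From now on $M_i,P_i,X_i,S_i$ denote the corresponding unions of intervals in the {\em first} copy of $F_0$, and $M\df M_1\cup M_2$.

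Call an edge of $F$ {\em red} if it has an end in $M$ or belongs to $K(P_1,P_2)$, and {\em blue} otherwise. Let $\Lambda$ consist of all blue edges together with $K(M_1,M_2)$. The set $M$ has measure 12 and induces two disjoint cliques of measure 6. So the red graph has measure $2\cdot 12\cdot 12-2\cdot 6^2+2=218$, and
$$
\nm\Lambda=88\cdot 12-218+72=88\cdot 12-12^2-2.
$$

It remains to check that $\Lambda$ is a blocker. Suppose that an alternating set $Q$ contains no edge of $\Lambda$. Then all edges of $F$ inside $Q$ are red, and $Q$ misses one of $M_1,M_2$; by symmetry, it misses $M_2$. Write $Q=\{a,b,c,d\}$, where $ab,cd$ are edges and $ac,bd$ are non-edges. This description is preserved by the permutations $(ab)(cd)$ and $(ac)(bd)$. Each of the edges $ab,cd$ either meets $M_1$ or lies in $K(P_1,P_2)$, so there are three cases.

\smallskip\noindent
{\bf Case 1:} both edges meet $M_1$. We may assume that $a\in M_1$. Since $M_1$ is a clique, we get in turn $c\notin M_1$, $d\in M_1$ and $b\notin M_1$. Each of $b,c$ is adjacent to exactly one of $a,d$. The only points outside $M_1$ with both a neighbor and a non-neighbor in $M_1$ are those of the clique $X_2$. So $bc$ is a blue edge.

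\smallskip\noindent
{\bf Case 2:} exactly one edge meets $M_1$. We may assume that $a\in P_1$, $b\in P_2$ and that $cd$ meets $M_1$. Since $a$ is adjacent to all of $M_1$, we have $c\notin M_1$ and $d\in M_1$. All neighbors of $d$ lie in $M_1\cup P_1\cup X_1\cup S_1\cup X_2$, and $a$ is adjacent to all other points of the first four sets. So $c\in X_2$, and $bc$ is again a blue edge.

\smallskip\noindent
{\bf Case 3:} both edges lie in $K(P_1,P_2)$. Then $Q$ has two points in $P_1$, and they form a blue edge.

\smallskip
Each case is contradictory, so $\Lambda$ is a blocker.
\end{proof}

\subsection{From a blocker to a counterexample} \label{plant}

\begin{lemma} \label{reduction}
Let $F$ be a pentagon-free graph on a set $Z$ of measure $z$, with all degrees equal to $\Delta$, and let $\Lambda$ be a blocker for $F$ with saving $\sigma>0$. Then for every integer $m\geq 2$ there is a 3-graph $H$ on a set $\Omega$ of measure $2(mz+\Delta)$ such that $\alpha(H)\leq 4$ and
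$$
\nm H=\frac{|\Omega|^3}4+\frac{3z\Delta^2}m-\frac{3\sigma^2}{4(2z+\Delta)}.
$$
\end{lemma}

The idea is to delete a copy of $F$ from one of two large cliques. The points of $Z$ lose degree $\Delta$, and we restore it by joining $Z$ to a set $C$ of measure $\Delta$ in the other clique. The points of $C$ then have excess degree $z$. We remove it by deleting edges spread evenly over the rest of their clique, which costs almost nothing.

\begin{proof}
Let
$$
h\df mz+\Delta,\qquad \nu\df\frac{\sigma}{2(2z+\Delta)}.
$$
Since $\sigma\leq z\Delta$, we have $\nu<\Delta$. Let $\Omega$ be the disjoint union of $Z$ and sets $V,A,B,C$ with
$$
|V|=\nu,\qquad |A|=h-z-\nu,\qquad |B|=mz,\qquad |C|=\Delta.
$$
Thus $|V\cup A\cup Z|=|B\cup C|=h$. Split $B$ into $B_1,\ldots,B_m$ of measure $z$, and $C$ into $C_1,\ldots,C_m$ of measure $\Delta/m$. The graph $G$ on $\Omega$ consists of:
\begin{itemize}
\item $K(V\cup A\cup Z)$, with the edges of $F$ removed;
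\item $K(B\cup C)$, with all $K(B_i,C_i)$ removed;
\item $K(Z,C)$.
\end{itemize}

\medskip\noindent
{\bf $G$ is pentagon-free.} The set $Z$ is a module that induces the complement of $F$, so we may contract it. After that, the points outside $C$ induce two cliques with no edges between them. An induced pentagon has at most two points in the clique $C$, and if there are two, they are consecutive. So it contains an induced path on three points outside $C$, which is impossible.

\medskip
Let $H_0\df\Mono(G)$. By Fact \ref{five}, $\alpha(H_0)\leq 4$. Points of $V\cup A$ have degree $h$, points of $Z$ have degree $h-\Delta+\Delta$, and points of $C$ have degree $h-z+z$. Points of $B$ have degree $h-\Delta/m$. By Fact \ref{goodman},
\begin{equation} \label{cost}
\nm{H_0}=\frac{|\Omega|^3}4+3mz\Bigl(\frac\Delta m\Bigr)^2=\frac{|\Omega|^3}4+\frac{3z\Delta^2}m.
\end{equation}
We have $H_0=H_0[V;L_0,A\cup Z]$, where $L_0$ consists of the edges of $G$ inside $A\cup Z$ and the non-edges of $G$ inside $B\cup C$. Define
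\begin{align*}
L&\df K(A)\cup K(C)\cup K(B_1)\cup K\bigl(Z,(B\cup C)\setminus B_1\bigr)\cup\Lambda,\\
H&\df H_0[V;L,A\cup Z\cup C].
\end{align*}

\medskip\noindent
{\bf $H$ has no independent 5-sets.} Suppose that $I$ is one. It meets $V$, because $\alpha(H_0)\leq 4$, and it has at most two points there. If $\#(I\cap V)=2$, then the other three points lie in the clique $B$ and form an edge. So $\#(I\cap V)=1$, and $Q\df I\setminus V$ is an alternating set of $G$ containing no edge of $L$. In particular, $Q$ has at most one point in each of $A$, $C$ and $B_1$. We again use Fact \ref{alt} a).

Suppose first that $Q$ misses $Z$. A point of $Q\cap A$ would have no neighbors in $Q$, so $Q\subseteq B\cup C$. Then three points of $Q$ lie in $B$ and form a triangle, a contradiction.

Suppose now that $Q$ meets $Z$. Then $Q\subseteq Z\cup A\cup B_1$. A point of $Q\cap B_1$ would have no neighbors in $Q$, so $Q$ misses $B_1$. A point of $Q\cap A$ would then have no non-neighbors, so $Q\subseteq Z$. Hence $Q$ is an alternating set of $F$ and contains an edge of $\Lambda\subseteq L$, again a contradiction.

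\medskip\noindent
{\bf Counting edges.} We have
\begin{align*}
\nm{L_0}&=\bigl((h-\nu)^2-z\Delta\bigr)+2z\Delta=(h-\nu)^2+z\Delta,\\
\nm L&=(h-\nu-z)^2+\Delta^2+z^2+2z(h-z)+(z\Delta-\Delta^2-\sigma)\\
&=(h-\nu)^2+z\Delta+2z\nu-\sigma.
\end{align*}
By \eqref{rewire} and the choice of $\nu$,
$$
\nm H-\nm{H_0}=3\nu(2z\nu-\sigma)+3\nu^2\Delta=-\frac{3\sigma^2}{4(2z+\Delta)}.
$$
Together with \eqref{cost}, this proves the lemma.
\end{proof}

We now apply Lemma \ref{reduction} to the graph from Lemma \ref{blocker}, for which $z=88$, $\Delta=12$ and $\sigma=2$. We obtain a 3-graph $H$ with $\alpha(H)\leq 4$ and
$$
|\Omega|=176m+24,\qquad \nm H=\frac{|\Omega|^3}4+\frac{38016}m-\frac 3{188}.
$$
For every $m\geq 3\cdot 10^6$ this gives $\nm H<|\Omega|^3/4-0.003$. For $m=3\cdot 10^6$ we have $|\Omega|^3<1.5\cdot 10^{26}$, and part a) of Theorem \ref{main} follows from \eqref{sample}.

For part b), note that $H$ induces on $A\cup B$ the disjoint union of two cliques. Deleting $V\cup Z\cup C$ and a subset of $B$ of measure $|B|-|A|$ leaves two equal cliques. The deleted set has measure $2(88+\nu)<177$, independently of $m$. So it suffices to fix $m\geq 3\cdot10^6$ large in terms of $\epsilon$, let $\delta\df 0.003/|\Omega|^3$, and choose $n$ points as in the derivation of \eqref{sample}. This completes the proof of Theorem \ref{main}.

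\section{Conclusion} \label{concl}

We made no attempt to optimize the constants, and we have no candidates for the true values of $\pi(K^3_5)$ and $\pi(K^3_6)$. It would be interesting to know whether they exceed Tur\'an's values by an amount comparable to the gap left by the flag algebra bounds.

The main remaining question is the $(3,4)$-conjecture. Both our constructions rely on a small module $Z$ that itself contains independent 4-sets, and there is no room for such a module when $t=4$. Still, Theorem \ref{main} b) shows that a conjectured extremal example can be optimal within a large natural class and yet fail to be a local optimum. It therefore seems worth deciding whether the Tur\'an--Brown--Kostochka examples are locally optimal among {\em all} 3-graphs without independent 4-sets.

\end{document}
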